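\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prob}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}

\newcommand{\qed}{\hspace*{\fill}\rule{7pt}{7pt}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}

\title{On the Density of Large Blowups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random graph with triangle density $\gamma$ has $K_{t,t,t}$-density $\gamma^{t^2}$. Shapira and Yuster proved that every graph with triangle density $\gamma$ comes close to this value for {\em some} bounded $t$, which depends on the graph. What can be said about a prescribed $t$?

We prove that for every graph $H$ and {\em every} $t\ge\log(1/\gamma)$, a graph with $H$-density $\gamma$ contains the $t$-blowup of $H$ with density at least $\gamma^{O_H(t^2)}$. It follows that a large $n$-vertex graph with $H$-density $\gamma$ contains a blowup of $H$ with parts of size $\Omega_H(\log n/\log(1/\gamma))$. This is the optimal form of Nikiforov's theorem, conjectured by Shapira and Yuster for triangles and by Gir\~ao, Hunter and Wigderson in general. The best previous bound was $\gamma^{1/2+o(1)}\log n$. We also show that the Shapira--Yuster bound $\gamma^{(1+\delta)t^2}$ holds for all $t\ge\log(1/\gamma)$ outside a set whose reciprocals sum to $O(1/\delta)$, and that exceptional values cannot be avoided.
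\end{abstract}

\section{Introduction}\label{intro}

Many theorems of extremal graph theory say that a graph with many copies of a small graph must contain a large and highly organized family of such copies. The K\H{o}v\'ari--S\'os--Tur\'an theorem does this for edges, and a theorem of Nikiforov \cite{N1,N2} does it for every fixed graph. For edges it has long been known that random graphs are essentially extremal. In this paper we show that the same is true for every fixed graph, once the blowup is moderately large.

We first fix some notation. The {\em $t$-blowup} $H[t]$ of a graph $H$ has an independent set of size $t$ for each vertex of $H$, and two of these sets are completely joined when the corresponding vertices are adjacent. Thus $K_3[t]=K_{t,t,t}$. The {\em $H$-density} $d_H(G)$ is the probability that a uniformly random map $V(H)\to V(G)$ is a homomorphism.\footnote{In \cite{SY} the two ends of an edge may be mapped to the same vertex. This amounts to adding loops to $G$, which our proofs allow. Numbered statements of \cite{SY} refer to the arXiv version of March 2009.} All logarithms are natural. The following problem was raised by Shapira and Yuster \cite{SY}.

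\begin{prob}\label{mainprob}
Given that $d_H(G)=\gamma$, how small can $d_{H[t]}(G)$ be?
\end{prob}

In a random graph of $H$-density $\gamma$, the $H[t]$-density is asymptotically $\gamma^{t^2}$. If $H$ has $h$ vertices, then $h$ applications of convexity give $d_{H[t]}(G)\ge\gamma^{t^h}$. The main theorem of \cite{SY} states that for all $0<\gamma,\delta<1$ there is a $T(\gamma,\delta)$ such that every large graph of triangle density $\gamma$ satisfies
\begin{equation}\label{SYbound}
d_{K_{t,t,t}}(G)\ge\gamma^{(1+\delta)t^2}
\end{equation}
for some $2\le t\le T(\gamma,\delta)$. This says nothing about any particular $t$, and the bound on $T$ comes from the strong regularity lemma. For a prescribed $t$, Alon (see \cite{SY}) proved the lower bound $\gamma^{t^2/\gamma^2}$, and a recent argument of Mubayi \cite{M} gives $2^{-3t^2/\gamma}$. In both bounds the coefficient of $t^2$ is polynomial in $1/\gamma$, while in the random graph it is logarithmic.

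\subsection{Large blowups and the main results}

Our main result answers Problem \ref{mainprob}, up to a constant factor in the exponent, for every $H$ and every $t\ge\log(1/\gamma)$.

\begin{theo}\label{maintheo}
Let $H$ be a graph on $h$ vertices and set $C=10^5h^8$. If $d_H(G)=\gamma$, where $0<\gamma<1$, then for every $t\ge1$,
$$
d_{H[t]}(G)\ge\gamma^{Ct(t+\log(1/\gamma))}\;.
$$
In particular, $d_{H[t]}(G)\ge\gamma^{2Ct^2}$ for every $t\ge\log(1/\gamma)$.
\end{theo}

Most of the work on this subject concerns the size of the largest blowup. Nikiforov \cite{N1,N2} showed that a large $n$-vertex graph of $H$-density $\gamma$ contains $H[t]$ with $t\ge c_H(\gamma)\log n$, where $c_H(\gamma)$ is a power of $\gamma$. R\"odl and Schacht \cite{RS} obtained $c_H(\gamma)\ge\gamma^{1+o(1)}$, Fox, Luo and Wigderson \cite{FLW} obtained $\gamma^{1-1/e(H)+o(1)}$, and Fox, Wigderson and Zhou \cite{FWZ} recently obtained $\gamma^{1/2+o(1)}$. The last bound was the best known even for triangles. Random graphs show that $c_H(\gamma)=O_H(1/\log(1/\gamma))$ whenever $H$ has an edge. Conjecture 3 of \cite{SY} asserts that this is the correct order for triangles. Gir\~ao, Hunter and Wigderson \cite{GHW} proved that it is the correct order for triangle-free $H$, and conjectured the same for all $H$. Theorem \ref{maintheo} implies both conjectures.

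\begin{theo}\label{theonik}
Let $H$ be a graph on $h$ vertices, set $c=10^{-6}h^{-9}$, and suppose that $e^{-\sqrt{c\log n}}\le\gamma\le1/2$. Then every $n$-vertex graph $G$ with $d_H(G)\ge\gamma$ contains a copy of $H[t]$ with
$$
t=\left\lfloor\frac{c\log n}{\log(1/\gamma)}\right\rfloor\;.
$$
\end{theo}

As observed in \cite{GHW}, such a result has a consequence for the $q$-color Ramsey number $r(F;q)$. The case $h=3$ of the following statement is Conjecture 1.6 of that paper.

\begin{coro}\label{cororamsey}
For every $h\ge2$ there is a $C_h$ such that $r(K_h[t];q)\le q^{C_ht}$ for all $q\ge2$ and all $t\ge t_0(h,q)$.
\end{coro}

\subsection{The constant in the exponent}

For triangles, the same method strengthens the theorem of Shapira and Yuster with no loss in the exponent. It shows that (\ref{SYbound}) holds for most values of $t$, in a sense which is uniform in $G$.

\begin{theo}\label{theosharp}
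There is an absolute constant $C_0$ with the following property. Let $0<\gamma,\delta<1$, let $G$ have triangle density $\gamma$, and let $\mathcal B$ be the set of integers $t\ge\max\{2,\log(1/\gamma)\}$ for which (\ref{SYbound}) fails. Then
$$
\sum_{t\in\mathcal B}\frac1t\le\frac{C_0}{\delta}\;.
$$
In particular, one can take $T(\gamma,\delta)=e^{C_0/\delta}(2+\log(1/\gamma))$.
\end{theo}

Conjecture 1 of \cite{SY} asserts that (\ref{SYbound}) holds with $\delta=0$ for every $t\ge2$. Our last result shows that it fails by a constant factor in the exponent, however large $t$ is.

\begin{theo}\label{theoupper}
There are absolute constants $\delta_0,\gamma_0>0$ such that for every $t\ge2$ and $0<\gamma\le\gamma_0$, there are graphs $G_n$ with $d_{K_3}(G_n)\to\gamma$ and
$$
\lim_{n\to\infty} d_{K_{t,t,t}}(G_n)\le\gamma^{(1+\delta_0)t^2}\;.
$$
\end{theo}

So the factor $2C$ in Theorem \ref{maintheo} cannot be replaced by $1+o(1)$, and the value of $t$ in the Shapira--Yuster theorem really has to depend on $G$.

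\subsection{Organization}

Section \ref{large} contains the proofs of Theorems \ref{maintheo} and \ref{theonik} and of Corollary \ref{cororamsey}. The main tool is the positivity argument of Kelley and Meka \cite{KM}, in the graph form developed by Kelley, Lovett and Meka \cite{KLM} and sharpened by Kelley and Lyu \cite{KL}. We prove the version that we need in full. Section \ref{constant} contains the proofs of Theorems \ref{theosharp} and \ref{theoupper}. In Section \ref{open} we discuss the range $t<\log(1/\gamma)$, in which Problem \ref{mainprob} remains open.

\section{The Density of Large Blowups}\label{large}

\subsection{Background on balanced systems}

It will be convenient to work with vertex-weighted multipartite graphs. An {\em $h$-system} $\cS$ is an $h$-partite graph whose classes are finite probability spaces $(V_1,\mu_1),\ldots,(V_h,\mu_h)$. Vertices of measure zero are always discarded. The symbol $\E$ and the norms $\|\cdot\|_p$ refer to the relevant product measure, and $a_+=\max\{a,0\}$.

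Let $\chi(v_1,\ldots,v_h)$ be the indicator that the vertices $v_i\in V_i$ form a clique. The {\em density} of $\cS$ is $\E\chi$. We write $d_t(\cS)$ for the probability that, when $t$ vertices are sampled independently from each class, all pairs of samples from different classes are adjacent.

Given $G$ and a graph $H$ on $\{1,\ldots,h\}$, let each $V_i$ be a copy of $V(G)$ with the uniform measure. Join $V_i$ to $V_j$ according to $G$ if $ij\in E(H)$, and completely otherwise. This system has density $d_H(G)$, and $d_t(\cS)=d_{H[t]}(G)$.

\begin{definition}{\bf ($\lambda$-balanced system)}
Let $0<\lambda<1$. A system of density $\rho>0$ is {\em $\lambda$-balanced} if for all $S_i\subseteq V_i$,
$$
\E\big[\chi\,\one_{S_1\times\cdots\times S_h}\big]\le\rho\prod_i\mu_i(S_i)^{1-\lambda}\;.
$$
\end{definition}

Up to normalization, this notion and the next lemma appear in \cite{FWZ}. A tuple $U=(U_1,\ldots,U_h)$ of nonempty sets $U_i\subseteq V_i$, with the conditional measures, induces a system $\cS[U]$. Denote its density by $\rho_U$ and put $\sigma_U=\prod_i\mu_i(U_i)$.

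\begin{lemma}\label{balance}
Let $\cS$ have density at least $e^{-L}$, and let $U$ maximize $\rho_U\sigma_U^\lambda$. Then $\cS[U]$ is $\lambda$-balanced, $\rho_U\ge e^{-L}$, $\sigma_U\ge e^{-L/\lambda}$, and $d_t(\cS)\ge\sigma_U^t\,d_t(\cS[U])$.
\end{lemma}

\paragraph{Proof:} For nonempty $S_i\subseteq U_i$, maximality gives $\rho_S\,\sigma_S/\sigma_U\le\rho_U(\sigma_S/\sigma_U)^{1-\lambda}$, which is the first claim. Comparison with $(V_1,\ldots,V_h)$ gives $\rho_U\sigma_U^\lambda\ge e^{-L}$, and both factors are at most $1$. Finally, $\sigma_U^t$ is the probability that all the samples fall in the sets $U_i$. $\qed$

\begin{definition}{\bf ($(\lambda,L)$-spread kernel)}
Let $0<\lambda<1\le L$, and let $(X,\mu)$ and $(Y,\nu)$ be finite probability spaces. A function $A:X\times Y\to[0,e^L]$ is {\em $(\lambda,L)$-spread} if $\E A=1$ and $\E[A\,\one_{S\times R}]\le(\mu(S)\nu(R))^{1-\lambda}$ for all $S\subseteq X$ and $R\subseteq Y$.
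\end{definition}

In a system of density $\rho$, the {\em marginal kernel} of the classes $V_i,V_j$ is
$$
A(x,y)=\rho^{-1}\,\E[\chi\mid v_i=x,\ v_j=y]\;.
$$
It vanishes on non-adjacent pairs. If the system is $\lambda$-balanced and $\rho\ge e^{-L}$, then all its marginal kernels are $(\lambda,L)$-spread.

\subsection{Main Idea and Main Obstacle}

Consider a $3$-system of density $e^{-L}$ with classes $X,Y,Z$. We would like to find $t$ vertices of $X$ whose common neighborhoods in $Y$ and $Z$ have measure $e^{-O(tL)}$ and still span a bipartite graph of density $e^{-O(L)}$. Each chosen vertex may therefore lower this density only by a factor of $1-O(L/t)$. We can afford to make the system $\lambda$-balanced with $\lambda\approx1/t$, since this costs a factor of $e^{-O(t^2L)}$. The obstacle is that balancedness rules out dense spots, whereas we have to rule out sparse ones. Passing to the complement of a neighborhood turns a sparse spot into a dense one, but it loses a factor equal to the measure of the neighborhood. This is the source of the power of $\gamma$ in \cite{FWZ}.

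Instead, we weight the edges by the marginal kernels. These are all spread at once, even if the three bipartite graphs are not. Spreadness controls the upper tail of the weighted codegree of a pair $(y,z)$. The Kelley--Meka argument then controls its lower tail, and shows that the weighted codegree is typically $1\pm O(\lambda L)$, even on the sparse set of edges between $Y$ and $Z$. Since this error is {\em linear} in both $\lambda$ and $L$, taking the $t$-th power costs only a factor of $e^{O(\lambda tL)}=e^{O(L)}$. We can therefore choose all $t$ vertices by one weighted dependent random choice, and then continue class by class as in \cite{GHW}.

\subsection{Some preliminary lemmas}

A {\em star function with $k$ leaves} is a function of the form
$$
P(y_1,\ldots,y_k)=\E_x\prod_{j=1}^kA_j(x,y_j)\;,
$$
where each $A_j:X\times Y_j\to[0,e^L]$ is $(\lambda,L)$-spread. The kernels need not be distinct. We write $P_j$ for the star function formed by the first $j$ kernels, and put $P_0=1$. We begin with the upper tail.

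\begin{lemma}\label{upper}
Let $P$ be a star function with $k$ leaves.
\begin{enumerate}
\item[(i)] If $0<t\le1/(2\lambda)$, then $\E P^t\le e^{2k^2\lambda tL}$.
\item[(ii)] If $k^2L\le p\le1/(4\lambda)$, then $\|(P-1)_+\|_p\le4\lambda p$.
\end{enumerate}
\end{lemma}

\paragraph{Proof:} Put $\bar P_j=\max\{1,P_j\}$. Fix $y_1,\ldots,y_{j-1}$ and let $f(x)=\prod_{i<j}A_i(x,y_i)$. Then $0\le f\le F=e^{(j-1)L}$ and $\E f=P_{j-1}$. Let $\nu$ be the measure on $Y_j$, and let $b=F^\lambda\bar P_{j-1}\ge1$. For $R\subseteq Y_j$, spreadness and concavity give
\begin{align*}
\E_{y_j}[P_j\one_R]&=\int_0^F\E\big[A_j\one_{\{f>s\}\times R}\big]\,ds
\le\nu(R)^{1-\lambda}\int_0^F\mu(f>s)^{1-\lambda}\,ds\\
&\le\nu(R)^{1-\lambda}F^\lambda P_{j-1}^{1-\lambda}\le b\,\nu(R)^{1-\lambda}\;.
\end{align*}
For $v\ge1$, apply this to $R=\{y_j:P_j>bv^{2\lambda}\}$ to get $\nu(R)\le v^{-2}$. As $b\ge1$, this $R$ is exactly the set on which $(\bar P_j/b)^{1/(2\lambda)}>v$. Hence $\E_{y_j}(\bar P_j/b)^{1/(2\lambda)}\le1+\int_1^\infty v^{-2}dv=2$, that is,
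$$
\E_{y_j}\bar P_j^{1/(2\lambda)}\le2e^{(j-1)L/2}\,\bar P_{j-1}^{1/(2\lambda)}\;.
$$
Iterating, we obtain
\begin{equation}\label{moment}
\E\bar P_k^{1/(2\lambda)}\le2^ke^{k(k-1)L/4}\le e^{k^2L}\;.
\end{equation}
Part (i) follows by Jensen's inequality. For (ii), let $u=\log\bar P_k$. Then $(P-1)_+\le ue^u$, and $u\le4\lambda p\,e^{u/(4\lambda p)-1}$ because $z\le e^{z-1}$ for all $z$. Since $p\le1/(4\lambda)$, we get
$$
(P-1)_+^p\le(4\lambda p/e)^p\,e^{u/(2\lambda)}\;.
$$
By (\ref{moment}) and $k^2L\le p$, the right side has mean at most $(4\lambda p)^p$. $\qed$

\bigskip

The next lemma combines the decoupling and positivity steps of \cite{KM,KLM}.

\begin{lemma}\label{positive}
Let $u,v$ be independent random vectors, each taking finitely many values in a Euclidean space, and let $u',v'$ be independent copies of them. For every even $p\ge2$,
$$
\|\langle u,v\rangle\|_p\le2\Big(\|\langle u,u'\rangle_+\|_{p+1}\,\|\langle v,v'\rangle_+\|_{p+1}\Big)^{1/2}\;.
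$$
\end{lemma}

\paragraph{Proof:} By the Cauchy--Schwarz inequality,
$$
\E\langle u,v\rangle^p=\langle\E u^{\otimes p},\E v^{\otimes p}\rangle\le\big(\E\langle u,u'\rangle^p\;\E\langle v,v'\rangle^p\big)^{1/2}\;.
$$
Let $M=\langle u,u'\rangle$. We have $\E M^{p+1}=|\E u^{\otimes(p+1)}|^2\ge0$. As $p+1$ is odd, this gives $\E|M|^{p+1}\le2\E M_+^{p+1}$. Hence $\|M\|_p\le\|M\|_{p+1}\le2\|M_+\|_{p+1}$, and the same holds for $\langle v,v'\rangle$. $\qed$

\bigskip

We can now prove the two-sided estimate. For two leaves it is essentially the result of Kelley and Lyu \cite{KL} on products of spread matrices. A counting lemma for general graphs, under a related notion of spreadness, was proved by Filmus, Hatami, Hosseini and Kelman \cite{FHHK}.

\begin{lemma}\label{star}
Let $P$ be a star function with $k$ leaves, and suppose that $\lambda\le1/(24k^2L)$. If $w:Y_1\times\cdots\times Y_k\to[0,e^L]$ satisfies $\E w=1$, then
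$$
\E\big[w\,|P-1|\big]\le160k^4\lambda L\;.
$$
\end{lemma}

\paragraph{Proof:} First, a star function $Q$ with one leaf satisfies
\begin{equation}\label{oneleaf}
Q\ge1-\lambda
\end{equation}
everywhere. Indeed, if the vertex $y\in Y$ has measure $r>0$, then spreadness applied to $X\times(Y\setminus\{y\})$ gives $1-rQ(y)\le(1-r)^{1-\lambda}\le1-(1-\lambda)r$.

Let $p$ be the least even integer with $p\ge4k^2L$. Put $p_j=p+2(k-j)$ for $1\le j\le k$, and put $\beta=24k^2\lambda L$. Since $p_1\le6k^2L\le1/(4\lambda)$, Lemma \ref{upper}(ii) shows that every star function $P^*$ with at most $2k$ leaves satisfies
\begin{equation}\label{allupper}
\|(P^*-1)_+\|_q\le\beta\qquad\mbox{for all }p\le q\le p_1\;.
\end{equation}
We prove by induction on $j$ that
\begin{equation}\label{lower}
\|(1-P_j)_+\|_{p_j}\le4j^2\beta\;.
\end{equation}
For $j=1$ this follows from (\ref{oneleaf}). For $j\ge2$, consider the independent random vectors
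$$
u=\prod_{i<j}A_i(\cdot,y_i)-1\;,\qquad v=A_j(\cdot,y_j)-1
$$
in $L^2(X,\mu)$. Expanding the inner product gives
$$
\langle u,u'\rangle=(P^*-1)+(1-P_{j-1})+(1-P'_{j-1})\;,
$$
where $P^*$ is a star function with $2j-2$ leaves and $P'_{j-1}$ is a copy of $P_{j-1}$. As $p_j+1\le p_{j-1}$, the induction hypothesis and (\ref{allupper}) yield
$$
\|\langle u,u'\rangle_+\|_{p_j+1}\le\beta+8(j-1)^2\beta\le9(j-1)^2\beta\;.
$$
In the same way, (\ref{oneleaf}) and (\ref{allupper}) yield $\|\langle v,v'\rangle_+\|_{p_j+1}\le\beta+2\lambda\le\frac32\beta$. Lemma \ref{positive} now gives $\|\langle u,v\rangle\|_{p_j}\le8(j-1)\beta$. With $Q=\E_xA_j(x,y_j)$ we have
$$
1-P_j=(1-P_{j-1})+(1-Q)-\langle u,v\rangle\;.
$$
Hence $\|(1-P_j)_+\|_{p_j}\le4(j-1)^2\beta+\lambda+8(j-1)\beta\le4j^2\beta$, proving (\ref{lower}).

By (\ref{allupper}) and (\ref{lower}), $\|P-1\|_p\le5k^2\beta=120k^4\lambda L$. Since $w$ is a probability density,
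$$
\E\big[w|P-1|\big]\le\big(\E\big[w|P-1|^p\big]\big)^{1/p}\le e^{L/p}\|P-1\|_p\;,
$$
and $e^{L/p}\le e^{1/4}<4/3$. $\qed$

\subsection{Proof of Theorem \ref{maintheo}}

Fix $h\ge2$ and $t\ge1$. For $L\ge1$, let $b_k(L)$ be the infimum of $d_t(\cS)$ over all $k$-systems of density at least $e^{-L}$. Clearly $b_1(L)=1$. We claim that for $1\le k<h$,
\begin{equation}\label{step}
b_{k+1}(L)\ge e^{-401h^5tL(t+L)}\,b_k(L')\;,\qquad\mbox{where }L'=(1+1/h)L+2\;.
\end{equation}

Take a $(k+1)$-system of density at least $e^{-L}$, and set
$$
\lambda=\frac1{400h^5(t+L)}\;.
$$
By Lemma \ref{balance}, at the cost of a factor $e^{-tL/\lambda}$ in $d_t$, we may assume that the system is $\lambda$-balanced and has density $\rho\ge e^{-L}$. Call its classes $X,Y_1,\ldots,Y_k$, and let $\nu_j$ be the measure on $Y_j$. Let $A_j$ be the marginal kernel of $X$ and $Y_j$, and let $P$ be the star function of $A_1,\ldots,A_k$. For $y=(y_1,\ldots,y_k)$, let $\chi'(y)$ be the indicator that $y$ is a clique, and put $w(y)=\rho^{-1}\E_x\chi(x,y)$. Then $\E w=1$ and $w\le e^L\chi'$.

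For $\bx=(x_1,\ldots,x_t)\in X^t$ define
$$
g_j(y_j)=\prod_{s=1}^tA_j(x_s,y_j)\;,\qquad
N(\bx)=\E_y\Big[w(y)\prod_{j=1}^kg_j(y_j)\Big]\;,\qquad
M(\bx)=\prod_{j=1}^k\E g_j\;.
$$
Averaging over $\bx$ gives $\E N=\E[wP^t]$ and $\E M=\E P^t$. By Lemma \ref{star}, we have $\E[wP]\ge1-\epsilon\ge e^{-2\epsilon}$, where $\epsilon=0.4L/(h(t+L))\le1/2$. Jensen's inequality and Lemma \ref{upper}(i) therefore give
$$
\E N\ge(\E[wP])^t\ge e^{-0.8L/h}\;,\qquad\E M\le e^{2k^2\lambda tL}\le e^{0.2L/h}\;.
$$
In particular, $\E N\ge e^{-L/h}\,\E M$.

Call $\bx$ {\em good} if it has the following two properties:
\begin{enumerate}
\item $N(\bx)\ge\frac14\E N$.
\item $N(\bx)\ge\frac14e^{-L/h}M(\bx)$.
\end{enumerate}
For each property, the tuples violating it contribute at most $\frac14\E N$ to $\E N$. Since $N\le e^{ktL}$ everywhere, we get
\begin{equation}\label{goodprob}
\Pr[\bx\mbox{ is good}]\ge\tfrac12e^{-L}e^{-ktL}\ge e^{-(k+2)tL}\;.
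\end{equation}

Fix a good $\bx$. As $w\le e^L$, the first property gives $M(\bx)\ge e^{-L}N(\bx)\ge e^{-4L}$. Let $\cS_{\bx}$ be the $k$-system on $Y_1,\ldots,Y_k$ with the measures $g_j\nu_j/\E g_j$. By the second property, its density is
$$
\frac{\E[\chi'\prod_jg_j]}{M(\bx)}\ge e^{-L}\,\frac{N(\bx)}{M(\bx)}\ge e^{-L'}\;.
$$
The function $e^{-tL}g_j$ is at most the indicator of the common neighborhood of $x_1,\ldots,x_t$ in $Y_j$. So if we sample $t$ vertices from each $(Y_j,\nu_j)$, the probability that they extend $\bx$ to a complete $(k+1)$-partite configuration is at least
$$
e^{-kt^2L}M(\bx)^t\,d_t(\cS_{\bx})\ge e^{-kt^2L-4tL}\,b_k(L')\;.
$$
Multiply this by (\ref{goodprob}) and by $e^{-tL/\lambda}$. The total loss in the exponent is at most $400h^5tL(t+L)+(2k+6)t^2L$. Since $2k+6\le h^5$, this proves (\ref{step}).

We now iterate. Let $L_0=L$ and $L_{i+1}=(1+1/h)L_i+2$. Then $L_i+2h=(1+1/h)^i(L+2h)$, so $L_i\le9hL$ for $i\le h$. Applying (\ref{step}) $h-1$ times, and using $401\cdot81<33000$, we obtain
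\begin{equation}\label{partite}
b_h(L)\ge e^{-KtL(t+L)}\;,\qquad\mbox{where }K=33000h^8\;.
\end{equation}

If $\gamma\le1/e$, the theorem follows by taking $L=\log(1/\gamma)$. If $\gamma>1/e$, we use tensor powers, as in \cite{SY}. Choose $m$ with $e^{-2}\le\gamma^m\le e^{-1}$. The $m$-th tensor power of $G$ has $F$-density $d_F(G)^m$ for every $F$. Applying (\ref{partite}) to it and taking $m$-th roots gives $d_{H[t]}(G)\ge\gamma^{Kt(t+2)}\ge\gamma^{Ct^2}$. $\qed$

\subsection{Proofs of Theorem \ref{theonik} and Corollary \ref{cororamsey}}

It remains to pass from homomorphisms to copies. We do so by sampling longer lists, as in \cite{GHW,M}.

\begin{lemma}\label{distinct}
Let $L\ge1$. Suppose that an $h$-system has density at least $e^{-L}$, and that each class has the uniform measure and at least $n$ vertices. If $\log n\ge3KL(2ht+L)$, then one can choose $ht$ distinct vertices from each class so that all chosen vertices from different classes are adjacent.
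\end{lemma}

\paragraph{Proof:} Sample a list of $s=2ht$ vertices from each class. If a list has fewer than $s/2$ distinct entries, then at least $s/2$ of its entries repeat earlier ones. The probability that this happens in some class is at most $h2^s(s/n)^{s/2}$. Since $\log n\ge3KL(s+L)$, this is less than $e^{-KsL(s+L)}$. The lemma follows from (\ref{partite}) with $s$ in place of $t$. $\qed$

\paragraph{Proof of Theorem \ref{theonik}:} We may assume that $h\ge2$ and $t\ge1$. Put $\ell=\log(1/\gamma)$ and $L=2\ell\ge1$. Both $\ell t$ and $\ell^2$ are at most $c\log n$, so
$$
3KL(2ht+L)\le12Kh(\ell t+\ell^2)\le24Khc\log n\le\log n\;.
$$
Apply Lemma \ref{distinct} to the system defined by $G$ and $H$. We get $h$ subsets of $V(G)$ of size $ht$, completely joined along the edges of $H$. They contain pairwise disjoint subsets of size $t$, and these span a copy of $H[t]$. $\qed$

\paragraph{Proof of Corollary \ref{cororamsey}:} Lemma 4.1 of \cite{GHW} gives an $\eta=\eta(h,q)>0$ with the following property. Every $q$-coloring of the edges of $K_N$, where $N\ge1/\eta$, has a color and $h$ disjoint sets of size at least $\eta N$, such that at least a $(2q)^{-\binom h2}$ fraction of their transversals are cliques in that color. Apply Lemma \ref{distinct} to these sets with $L=h^2\log q$. If $N=q^{7Kh^3t}$, then $\log(\eta N)=7KhtL-\log(1/\eta)$, so its hypothesis holds for all large $t$. $\qed$

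\section{The Constant in the Exponent}\label{constant}

In this section $H$ is a triangle. The proof of Theorem \ref{maintheo} lost a constant factor when it bounded each kernel by $e^L$. To prove Theorem \ref{theosharp} we replace this bound by an entropy computation, of the kind familiar from work on Sidorenko's conjecture \cite{Sz}.

For a random variable $\xi$ with values in a product of classes, let $D(\xi)$ be its relative entropy with respect to the product measure, and let $D(\xi\mid\zeta)=D(\xi,\zeta)-D(\zeta)$. We write $\mathbf E$ for expectation over such random variables, and keep $\E$ for the product measure. We use two standard facts. First, if $f\ge0$ is positive on the support of $\xi$, then
\begin{equation}\label{gibbs}
D(\xi)\ge\mathbf E\log f(\xi)-\log\E f\;.
\end{equation}
In particular $D(\xi)\ge0$, and the support of $\xi$ has measure at least $e^{-D(\xi)}$. Second, $D(\xi_1,\ldots,\xi_t\mid\zeta)\ge\sum_iD(\xi_i\mid\zeta)$, with equality if the $\xi_i$ are independent given $\zeta$.

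\begin{lemma}\label{sharpcount}
Suppose that $1\le L\le t\le10^{-5}/\lambda$. If $\cS$ is a $\lambda$-balanced $3$-system of density $\rho\ge e^{-L}$, then
$$
d_t(\cS)\ge\rho^{t^2}e^{-10^5\lambda Lt^3}\;.
$$
\end{lemma}

\paragraph{Proof:} Let $A(x,y)$, $B(x,z)$ and $W(y,z)$ be the three marginal kernels. Put
$$
P(y,z)=\E_x[AB]\;,\qquad\kappa=\E[ABW]=\E[WP]\;,\qquad\epsilon=2560\lambda L\le1/2\;.
$$
Lemma \ref{star} with $k=2$ gives $|\kappa-1|\le\epsilon$. Let $(x,y,z)$ be a random triangle with density $ABW/\kappa$, and put
$$
\alpha=\mathbf E\log A(x,y)\;,\qquad\beta=\mathbf E\log B(x,z)\;,\qquad\omega=\mathbf E\log W(y,z)\;.
$$

We first show that
\begin{equation}\label{sumbound}
\alpha+\beta+\omega\le\log(1/\rho)+16\epsilon L\;.
\end{equation}
We have $\kappa\alpha=\E[QA\log A]$, where $Q(x,y)=\E_z[BW]$ is a star function with two leaves. Since $|A\log A|\le LA+1$, Lemma \ref{star} with $w=A$ and with $w=1$ gives $\kappa\alpha\le\E[A\log A]+2\epsilon L$. The same holds for $\beta$ and $\omega$. As $A,B,W$ are the marginals of the probability density $\chi/\rho$, Jensen's inequality gives
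$$
\E[A\log A]+\E[B\log B]+\E[W\log W]=\E\Big[\frac\chi\rho\log(ABW)\Big]\le\log\frac\kappa\rho\;.
$$
Thus $\kappa(\alpha+\beta+\omega)\le\log(1/\rho)+7\epsilon L$. Now (\ref{sumbound}) follows from $1/\kappa\le1+2\epsilon\le2$.

Next we build a random homomorphism of $K_{t,t,t}$. Let $\bx$ consist of $t$ conditionally independent copies of $x$ given $(y,z)$. Let $\by$ consist of $t$ conditionally independent copies of $y$ given $(\bx,z)$. Finally, let $\bz$ consist of $t$ conditionally independent copies of $z$ given $(\bx,\by)$. Every triple $(x_i,y_j,z_k)$ has the law of $(x,y,z)$, and so is a triangle. Hence $d_t(\cS)\ge e^{-D(\bx,\by,\bz)}$. By construction,
\begin{align*}
D(\by,\bz\mid\bx)&=tD(\by,z\mid\bx)-(t-1)D(\by\mid\bx)\;,\\
D(\by,z\mid\bx)&=tD(y,z\mid\bx)-(t-1)D(z\mid\bx)\;.
\end{align*}
Using $D(\by\mid\bx)\ge tD(y\mid\bx)$ and $(t^2-1)D(\bx)\ge t(t-1)D(\bx)$, we get
\begin{equation}\label{entropy}
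D(\bx,\by,\bz)\le t^2D(\bx,y,z)-t(t-1)\big(D(\bx)+D(y\mid\bx)+D(z\mid\bx)\big)\;.
\end{equation}

We estimate the two terms separately. On its support, $(\bx,y,z)$ has density
$$
\kappa^{-1}W(y,z)P(y,z)^{1-t}\prod_{s=1}^tA(x_s,y)B(x_s,z)\;.
$$
Since $\mathbf E[1/P]\le1/\kappa$, we have $\mathbf E\log P\ge\log\kappa\ge-2\epsilon$. Therefore
$$
D(\bx,y,z)\le\omega+t(\alpha+\beta)+2\epsilon t\;.
$$
For the second term, let $M(\bx)=\E_y\prod_sA(x_s,y)\cdot\E_z\prod_sB(x_s,z)$. Applying (\ref{gibbs}) to $y$ and to $z$ conditionally on $\bx$ gives
$$
D(y\mid\bx)+D(z\mid\bx)\ge t(\alpha+\beta)-\mathbf E\log M(\bx)\;.
$$
Applying it to $\bx$ gives $D(\bx)\ge\mathbf E\log M(\bx)-\log\E M$, and $\E M=\E P^t\le e^{8\lambda tL}$ by Lemma \ref{upper}(i). Substituting into (\ref{entropy}), we obtain
$$
D(\bx,\by,\bz)\le t^2(\alpha+\beta+\omega)+2\epsilon t^3+8\lambda Lt^3\;.
$$
By (\ref{sumbound}) and $L\le t$, this is at most $t^2\log(1/\rho)+(18\cdot2560+8)\lambda Lt^3$. $\qed$

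\paragraph{Proof of Theorem \ref{theosharp}:} If $\gamma>1/e$, replace $G$ by a tensor power whose triangle density lies in $[e^{-2},e^{-1}]$. This does not change $\mathcal B$. We may thus assume that $L=\log(1/\gamma)\ge1$. In the $3$-system defined by $G$, let
$$
\phi(\lambda)=\frac1L\min_U\Big(\log\frac1{\rho_U}+\lambda\log\frac1{\sigma_U}\Big)\;.
$$
This function is nondecreasing and takes values in $[0,1]$. If $U$ attains the minimum at $\lambda$, then using the same $U$ at $\lambda/2$ shows that
$$
\log(1/\sigma_U)\le2L\big(\phi(\lambda)-\phi(\lambda/2)\big)/\lambda\;.
$$
Also $\log(1/\rho_U)\le L\phi(\lambda)$. So whenever $L\le t\le10^{-5}/\lambda$, Lemmas \ref{balance} and \ref{sharpcount} give
\begin{equation}\label{scale}
\frac{\log(1/d_{K_{t,t,t}}(G))}{t^2L}\le\phi(\lambda)+\frac{2(\phi(\lambda)-\phi(\lambda/2))}{\lambda t}+10^5\lambda t\;.
\end{equation}

For $j\ge1$ put $u_j=1+\delta-\phi(2^{-j})$. This is a nondecreasing sequence in $[\delta,2]$. For $t\in\mathcal B$, let $j=j(t)$ be the least index with $10^5t2^{-j}\le u_j/2$. Then $j\ge2$, and by minimality
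\begin{equation}\label{window}
u_{j-1}/4<10^5t2^{-j}\le u_j/2\le1\;.
\end{equation}
Apply (\ref{scale}) with $\lambda=2^{-j}$. Its left side exceeds $1+\delta$, and so
$$
u_{j+1}-u_j>\tfrac14t2^{-j}u_j>a\,u_{j-1}u_j\;,\qquad\mbox{where }a=1/(16\cdot10^5)\;.
$$
Hence $u_{j+1}>u_{j-1}(1+au_{j-1})$, which gives $1/u_{j-1}-1/u_{j+1}>a/2$. The numbers $1/u_{j-1}-1/u_{j+1}$ are nonnegative, and their sum over all $j\ge2$ is at most $2/\delta$. So $j(t)$ takes at most $4/(a\delta)$ values on $\mathcal B$.

By (\ref{window}), the integers $t$ with $j(t)=j$ lie in an interval whose endpoints have ratio $2u_j/u_{j-1}$. Their reciprocals therefore sum to at most $2+\log(u_j/u_{j-1})$. Summing over $j$, we get
$$
\sum_{t\in\mathcal B}\frac1t\le\frac8{a\delta}+\log\frac2\delta\le\frac{C_0}\delta\;.
$$
Finally, let $t_0=\lceil\max\{2,\log(1/\gamma)\}\rceil$. The reciprocals of the integers in $[t_0,e^{C_0/\delta}t_0]$ sum to more than $C_0/\delta$, so one of these integers is not in $\mathcal B$. $\qed$

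\bigskip

The construction for Theorem \ref{theoupper} is a high tensor power of a slightly bipartite weighted graph. Tensor powers were used in a similar way to create a deficit of triangles in \cite{SSTZ}. For a symmetric function $W$ on a finite set, let $d_F(W)=\E\prod_{uv\in E(F)}W(x_u,x_v)$. If $0\le W\le1$, then the $W$-random graphs $G_n$ almost surely satisfy $d_F(G_n)\to d_F(W)$ for every $F$ \cite{LS}. It is therefore enough to construct a suitable $W$.

\paragraph{Proof of Theorem \ref{theoupper}:} Let $0<s<1/10$ be a small absolute constant, and assume that $L=\log(1/\gamma)\ge128/s$. Put $a=s/t$ and $m=\lfloor L/(8a^2)\rfloor$. For $x,y\in\{-1,1\}^m$ let
$$
U(x,y)=\prod_{i=1}^m(1-ax_iy_i)\;.
$$
Then $d_F(U)=\big(\sum_{E'}(-a)^{|E'|}\big)^m$, where $E'$ ranges over the subsets of $E(F)$ in which all degrees are even. In particular $d_{K_3}(U)=(1-a^3)^m$.

Take $F=K_{t,t,t}$. Each such $E'$ is an edge-disjoint union of cycles, and $F$ has $t^3$ triangles and at most $(3t)^\ell$ cycles of length $\ell$. Hence
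$$
\sum_{E'}a^{|E'|}\le\exp\Big(s^3+\sum_{\ell\ge4}(3s)^\ell\Big)=1+s^3+O(s^4)\;,
$$
with an absolute implied constant. The empty set and the triangles contribute $1+s^3$ to this sum, so all other sets contribute $O(s^4)$. Restoring the signs gives $d_F(U)\le(1-s^3+O(s^4))^m$. Since $t^2a^3\le s^3/2$, for small enough $s$ we get
\begin{equation}\label{ratio}
d_F(U)\le e^{-s^3m/4}\,d_{K_3}(U)^{t^2}\;.
\end{equation}

We now truncate $U$. Choose $(x,y,z)$ with probability proportional to $U(x,y)U(y,z)U(x,z)$. The $m$ coordinates are independent, and $x_iy_i$ has mean $-a/(1+a+a^2)\ge-a$. So $U(x,y)$ has mean at most $e^{a^2m}$. Let $p=e^{-a^2m}/6$ and $W_0=\min\{1,pU\}$. By Markov's inequality, with probability at least $1/2$ none of the three pairs has $pU>1$. Thus
$$
\gamma_1:=d_{K_3}(W_0)\ge\tfrac12p^3d_{K_3}(U)\ge e^{-4a^2m}/432\ge e^{-L/2}/432\ge\gamma\;.
$$
On the other hand, $d_F(W_0)\le p^{3t^2}d_F(U)$. By (\ref{ratio}) and $m\ge L/(16a^2)$,
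$$
d_F(W_0)/\gamma_1^{t^2}\le2^{t^2}e^{-sLt^2/64}\le e^{-sLt^2/128}\;.
$$
The ratio $d_F/d_{K_3}^{t^2}$ does not change when $W_0$ is multiplied by a constant. Hence $W=(\gamma/\gamma_1)^{1/3}W_0$ has triangle density $\gamma$ and satisfies $d_F(W)\le\gamma^{(1+s/128)t^2}$. $\qed$

\section{Concluding Remarks and Open Problems}\label{open}

\begin{itemize}

\item We have not determined the order of the exponent in Problem \ref{mainprob} when $t$ is much smaller than $\log(1/\gamma)$. In this range Theorem \ref{maintheo} gives $\gamma^{O(t\log(1/\gamma))}$. For triangles, this improves on $\gamma^{t^3}$ only when $t$ exceeds a constant multiple of $\sqrt{\log(1/\gamma)}$.

\begin{prob}\label{probsmall}
Is there an absolute constant $C$ such that $d_{K_{t,t,t}}(G)\ge d_{K_3}(G)^{Ct^2}$ for all $G$ and all $t$?
\end{prob}

A positive answer would remove the lower bound on $\gamma$ in Theorem \ref{theonik} for triangles. Our argument stops short of this because Lemma \ref{star} needs $\lambda=O(1/L)$, and passing to a system which is that well balanced may shrink the classes by a factor of $e^{-\Theta(L^2)}$. The question from \cite{SY} of improving the exponent $8$ for $K_{2,2,2}$ is also left open.

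\item For triangles, the constant $c$ in Theorem \ref{theonik} is certainly far from optimal. It would be interesting to determine the best constant, and the best dependence on $\delta$ in Theorem \ref{theosharp}.

\end{itemize}

\end{document}
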